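# On the tensor categories attached to instanton bundles on $\mathbb P^{2n+1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every mathematical instanton bundle of rank $2n$ on $\mathbb P^{2n+1}$ is stable, as conjectured by Ancona and Ottaviani. We then determine the tensor category generated by such a bundle. It is $\mathrm{Rep}(Sp_{2n})$ if the bundle is selfdual and $\mathrm{Rep}(SL_{2n})$ otherwise, and the group attached to several inequivalent instantons is the product of the individual groups. The proofs regard the fibres of an instanton as Duflo–Serganova cohomology and lift tensors from the bundle to a superspace.

## 1. Introduction

### 1.1. Instanton bundles

We work over $\mathbb C$, and stability means slope stability. An *instanton bundle* of rank $r$ and charge $k\ge1$ on $\mathbb P^N$ is the cohomology $E$ of a monad
$$\mathcal O(-1)^{k}\longrightarrow\mathcal O^{r+2k}\longrightarrow\mathcal O(1)^{k},\tag{1}$$
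in which the first map is injective and the second is surjective on every fibre. We call $E$ a *mathematical instanton* if $N=2n+1$ and $r=2n$. No symplectic structure and no condition on the splitting type is imposed.

For $n=1$ these are the bundles of the ADHM construction. Okonek and Spindler [OS] introduced them for all $n$, and Spindler and Trautmann [ST] studied the special ones. Ancona and Ottaviani [AO] showed that mathematical instantons are simple, that the special symplectic ones are stable, and that all of them are stable on $\mathbb P^5$. The stability of every mathematical instanton is the conjecture that goes back to their paper. Semistability is known in a wider range of ranks [J], [JM]. As far as we know, the conjecture has remained open for every $n\geq3$.

**Theorem 1.1.** *Every mathematical instanton bundle on $\mathbb P^{2n+1}$ is stable.*

The usual test for stability asks that the exterior powers of $E$ have no sections. It fails for symplectic bundles when $n\ge 2$, and we do not try to compute these sections. We show instead that none of them is decomposable.

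### 1.2. The Tannaka category of an instanton

The direct summands of tensor words in a stable bundle $E$ of degree zero and its dual form a semisimple tannakian category $\langle E\rangle$. Its group $H_E$ is the holonomy group of Balaji and Kollár [BK].

**Theorem 1.2 (Structure theorem).** *Let $E$ be a mathematical instanton on $\mathbb P^{2n+1}$. Then $H_E=Sp_{2n}$ if $E\cong E^\vee$, and $H_E=SL_{2n}$ otherwise. In both cases $E$ corresponds to the standard representation.*

**Theorem 1.3.** *Let $E_1,\dots,E_s$ be mathematical instantons on $\mathbb P^{2n+1}$ such that $E_i$ is isomorphic to neither $E_j$ nor $E_j^\vee$ for $i\neq j$. The Tannaka group of the category that they generate is $H_{E_1}\times\dots\times H_{E_s}$.*

Iterated tensor products of instantons therefore split into stable bundles according to the Clebsch–Gordan rules of types $A$ and $C$. For example, the bundles $\mathrm{Sym}^m E$ and $E_1\otimes\dots\otimes E_s$ are stable. If $E$ is not selfdual, every nonzero Schur power of $E$ is stable.

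The arguments also give results in other ranks.

**Theorem 1.4.** *Let $E$ be an instanton bundle of rank $r$ on $\mathbb P^N$, where $N\ge2$.*

1. *If $r\le 2\lfloor N/2\rfloor+1$ and $H^0(E)=H^0(E^\vee)=0$, then $E$ is stable.*
2. *If $N\geq7$ and $E$ is stable, then every simple ideal of $\mathrm{Lie}(H_E)$ is isomorphic to $\mathfrak{sl}_m$, $\mathfrak{so}_m$ or $\mathfrak{sp}_m$ for some $m\ge N-1$.*

Here $m$ always denotes the dimension of the standard representation.

### 1.3. Relation to supergroups

Our starting point is the work of Heidersdorf and Weissauer [HW] on $GL(n|n)$. They use the Duflo–Serganova functor $DS$ of [DS] on a subcategory in which all superdimensions are nonnegative. There it respects negligible objects and descends to the semisimple quotient of André and Kahn [AK]. It thereby relates two Tannaka groups, and bounds on small representations are used to identify them.

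By the correspondence of Bernstein, Gelfand and Gelfand [BGG], the monad (1) is a superspace $M$ of dimension $(r+2k\,|\,2k)$ with a linear family of odd operators $v$ of square zero. The fibre of $E$ at $[v]$ is $DS_v(M)$. The required positivity holds in the tensor category generated by $M$, and its semisimple quotient turns out to be $\langle E\rangle$.

We exploit this comparison in the direction opposite to $DS$. In tensor degree at most $N$ the functor loses no information, so tensors on $E$ and the identities between them lift to $M$.

* A destabilizing subsheaf lifts to a solution of the Plücker equations in the superspace $M$. The sign rule allows only solutions without odd components.
* A simple factor of $\mathrm{Lie}(H_E)$ lifts to a Lie superalgebra with nondegenerate Killing form. These were classified by Kac [K].

### 1.4. Structure of the article

Section 2 sets up the functors and proves the lifting lemma. Section 3 contains two results on small modules. Stability is proved in Section 4. We construct the Tannaka groups in Section 5, lift their simple factors in Section 6, and prove the structure theorems in Section 7.

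### 1.5. Outlook

We do not decide whether every mathematical instanton is trivial on a general line. Direct sums show that the bound in Theorem 1.4(1) is sharp for $N=2,3$. We do not know the optimal bound for larger $N$.

## 2. Cohomological tensor functors

### 2.1. Modules

Let $V$ be a vector space of dimension $N+1$, and let $\mathbb P^N$ be the space of lines in $V$. A *module* is a finite dimensional graded module $Z=\bigoplus Z_i$ over the exterior algebra of $V$, with $V$ in degree one. We regard $Z$ as a superspace, with parity equal to the degree modulo 2. It is then a representation of the purely odd abelian Lie superalgebra $V$.

Modules form a rigid symmetric tensor category, whose morphisms preserve degrees. Exterior and symmetric powers are taken with the sign rule. We write $Z_j^V$ for the space of vectors of degree $j$ killed by $V$. We say that $Z$ has *amplitude at most $\ell$* if $Z_i=0$ for $|i|>\ell$.

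### 2.2. The Duflo–Serganova functor

For $0\ne v\in V$ put $DS_v(Z)=\ker v/\operatorname{im}v$. By the Künneth formula this is a symmetric tensor functor to graded superspaces. It is the fibrewise cohomology of the complex
$$L(Z):\qquad\cdots\longrightarrow Z_i\otimes\mathcal O(i)\longrightarrow Z_{i+1}\otimes\mathcal O(i+1)\longrightarrow\cdots$$
whose differential at $[v]$ is given by $v$.

Call $Z$ *pure* if $DS_v(Z)$ is concentrated in degree zero for every $v\neq0$. In this case
$$\mathcal E(Z)=\mathcal H^0(L(Z))$$
is a vector bundle of rank $\operatorname{sdim}Z$, with fibres $DS_v(Z)$. Pure modules are closed under tensor products, duals and direct summands, and $\mathcal E$ is a symmetric tensor functor on them.

A monad (1) is the same as a pure module
$$M=A\oplus B\oplus C$$
in degrees $-1,0,1$, with $\dim A=\dim C=k$. Its cohomology is $E=\mathcal E(M)$. The dual module shows that $E^\vee$ is also an instanton bundle. The total Chern class of $E$ is $(1-h^2)^{-k}$, where $h$ is the hyperplane class. In particular $\det E$ is trivial.

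### 2.3. Lifting

**Lemma 2.1.** *Let $Z$ be pure.*

1. *For every $j$ there is a natural surjection $Z_j^V\to H^j(\mathcal E(Z)(-j))$. It is bijective if $Z_{j-N-1}=0$.*
2. *If $Z_{-N}=0$, then $H^0(\mathcal E(Z)(-c))=0$ for all $c>0$.*

*Proof.* Consider the spectral sequence
$$E_1^{i,t}=Z_i\otimes H^t(\mathcal O(i-j))\ \Longrightarrow\ H^{i+t}(\mathcal E(Z)(-j)).$$
Only the rows $t=0$ and $t=N$ occur. In total degree $j$ the term with $t=N$ vanishes, because $H^N(\mathcal O(-N))=0$. Since $H^0(\mathcal O(-1))=0$, we have
$$E_2^{j,0}=\ker(Z_j\to Z_{j+1}\otimes V^*)=Z_j^V.$$
The only later differential that involves this term arrives from position $(j-N-1,N)$. This proves (1).

For the twist by $-c$, the terms of total degree zero are $Z_0\otimes H^0(\mathcal O(-c))$ and $Z_{-N}\otimes H^N(\mathcal O(-N-c))$. Both vanish, which proves (2). ∎

Applying (1) with $j=0$ to $Z'\otimes Z^*$ gives the following statement.

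**Corollary 2.2.** *The functor $\mathcal E$ is full. If $Z$ and $Z'$ are pure of amplitudes at most $\ell$ and $\ell'$, and $\ell+\ell'\le N$, then*
$$\operatorname{Hom}(Z,Z')\cong\operatorname{Hom}(\mathcal E(Z),\mathcal E(Z')).$$

In particular, suppose both amplitudes are at most $N/2$. Then a morphism $f$ is invertible whenever $\mathcal E(f)$ is.

## 3. Small modules

### 3.1. A bound on the superdimension

**Lemma 3.1.** *Let $W$ be a pure module whose degrees lie among three consecutive integers, one of which is zero. If $W\ne W_0$, then $\operatorname{sdim}W\ge N-1$.*

*Proof.* Modulo $h^{N+1}$, the total Chern class of $\mathcal E(W)$ is the power series
$$f(h)=\prod_i(1+ih)^{(-1)^i\dim W_i}=\sum_m f_mh^m.$$
Let $a,b$ be the two nonzero integers among the three. Then
$$(1+ah)(1+bh)f'=(p+qh)f$$
for certain constants $p,q$. Comparing coefficients expresses $(m+1)f_{m+1}$ as a linear combination of $f_m$ and $f_{m-1}$.

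If $\mathcal E(W)$ has rank at most $N-2$, then $f_{N-1}=f_N=0$. The recursion now shows that $f$ is a polynomial. Hence $W_1=W_{-1}=0$, so $V$ acts trivially, and purity gives $W=W_0$. ∎

### 3.2. Mathematical instantons

In this subsection $N=2n+1$, and $E=\mathcal E(M)$ has rank $2n$. The next lemma is a form of the nonvanishing of the determinant of Costa and Ottaviani [CO].

**Lemma 3.2.** *We have $(\Lambda^{n+1}M)_n^V=0$.*

*Proof.* The module $\Lambda^{n+1}M$ vanishes in degree $n-N-1=-n-2$. By Lemma 2.1 the space in question is therefore $H^n(\Lambda^{n+1}E(-n))$. Since $\det E$ is trivial, this equals $H^n(\Lambda^{n-1}E^\vee(-n))$. By the same lemma, the latter is a quotient of $(\Lambda^{n-1}M^*)_n^V$, which is zero for reasons of degree. ∎

The two consequences below are known, from [AO] and [FFM] respectively. We include short proofs. Note that $(\Lambda^{n+1}M)_n=B\otimes\mathrm{Sym}^nC$, where the symmetric power is the ordinary one.

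**Corollary 3.3.**

1. *$H^0(E)=0$.*
2. *$E$ carries no nondegenerate symmetric bilinear form.*

*Proof.* (1) A nonzero section comes from a nonzero vector $b\in B$ killed by $V$. For $0\ne c\in C$, the element $b\otimes c^n$ contradicts Lemma 3.2.

(2) By Corollary 2.2, such a form lifts to a nondegenerate invariant supersymmetric form $\langle\,,\rangle$ on $M$. This form is symmetric on $B$ and puts $A$ and $C$ in duality.

Let $a,a'\in A$ and $v,w\in V$. By invariance, $\langle va,wa'\rangle$ equals $\langle wva,a'\rangle$ up to a fixed sign. It is thus antisymmetric in $v,w$. By symmetry on $B$, it is also antisymmetric in $a,a'$.

Choose dual bases $a_i$ of $A$ and $c_i$ of $C$, and fix $v\neq0$. As $v$ is injective on $A$, the element
$$z=\sum_i va_i\otimes c_i\,c_1^{\,n-1}$$
is nonzero. For every $w\in V$ we have
$$wz=\pm\sum_{i,j}\langle va_i,wa_j\rangle\,c_jc_i\,c_1^{\,n-1}=0.$$
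This again contradicts Lemma 3.2. ∎

## 4. Stability

### 4.1. Plücker equations in a superspace

Let $U=U_{\bar0}\oplus U_{\bar1}$ be a superspace. The symmetric group $S_{2q}$ acts on $U^{\otimes2q}$ by the sign rule. Put
$$\Omega=\sum_{i\le q<j}(i\ j)\in\mathbb C[S_{2q}].$$
We regard $\Lambda^qU$ as a subspace of $U^{\otimes q}$.

Suppose that $U$ is purely even and that $e=u_1\wedge\dots\wedge u_q$. Then
$$\Omega(e\otimes e)=q\cdot e\otimes e.\tag{2}$$
Indeed, extend the $u_i$ to a basis. Then $\Omega$ is the operator $\sum_{a,b}E_{ab}\otimes E_{ba}$. Its terms with $a\ne b$ kill $e\otimes e$, and the remaining terms contribute $q$. Equation (2) is Kostant's form of the Plücker relations.

**Lemma 4.1.** *Let $U$ be any superspace. If $e\in\Lambda^qU$ satisfies (2), then $e\in\Lambda^qU_{\bar0}$.*

*Proof.* Assume $e\neq0$. Write $e=\sum_m e_m$ according to the decomposition
$$\Lambda^qU=\bigoplus_m\Lambda^{q-m}U_{\bar0}\otimes\mathrm{Sym}^mU_{\bar1},$$
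with ordinary exterior and symmetric powers on the right. Let $m$ be maximal with $e_m\neq0$. The operator $\Omega$ preserves the number of odd factors, and the part of $e\otimes e$ with $2m$ odd factors is $e_m\otimes e_m$. So $e_m$ also satisfies (2).

The solutions of (2) in the $m$-th summand form a closed cone that is stable under $GL(U_{\bar0})\times GL(U_{\bar1})$. This summand is irreducible. By Borel's fixed point theorem, the cone contains a highest weight vector
$$u=(b_1\wedge\dots\wedge b_{q-m})\otimes y^m.$$
Here the $b_i$ are distinct members of a basis of $U_{\bar0}$, and $y$ is a member of a basis of $U_{\bar 1}$.

The vector $u$ is a linear combination of pure tensors whose entries are $b_1,\dots,b_{q-m},y,\dots,y$ in some order. Let $t$ and $t'$ be two such tensors. A transposition $(i\ j)$ with $i\le q<j$ changes the multiset of the first $q$ entries of $t\otimes t'$, unless the entries in positions $i$ and $j$ agree. There are $q-m$ pairs of agreeing even entries, and each of these transpositions fixes $t\otimes t'$. There are $m^2$ pairs of agreeing odd entries, and each of these transpositions multiplies $t\otimes t'$ by $-1$.

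Now project equation (2) for $u$ to the span of the pure tensors whose first $q$ entries form the given multiset. We obtain
$$q-m-m^2=q.$$
Hence $m=0$. ∎

### 4.2. Subsheaves of small rank

**Theorem 4.2.** *Let $E$ be an instanton bundle of any rank on $\mathbb P^N$. Let $F\subset E$ be a subsheaf of rank $q$, with $1\le q\le N/2$ and $c_1(F)\ge0$. Then $c_1(F)=0$ and $h^0(E)\ge q$.*

*Proof.* Write $E=\mathcal E(M)$ and $c=c_1(F)$. The determinant of $F$ defines a nonzero section $s$ of $\Lambda^qE(-c)$, which is decomposable at a general point. The module $\Lambda^qM$ has amplitude at most $q<N$. Lemma 2.1 shows that $c=0$ and that $s$ is the image of a nonzero vector
$$e\in(\Lambda^qM)_0^V.$$

Consider
$$\Omega(e\otimes e)-q\cdot e\otimes e\ \in\ (M^{\otimes2q})_0^V.$$
Since $\mathcal E$ is a symmetric tensor functor, the corresponding section of $E^{\otimes2q}$ is $\Omega(s\otimes s)-q\cdot s\otimes s$. This section vanishes at a general point by (2), so it is zero. The module $M^{\otimes 2q}$ has amplitude at most $2q\le N$. Lemma 2.1 therefore shows that $e$ itself satisfies (2).

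The even part of $M$ is $B$, so Lemma 4.1 gives $e\in\Lambda^qB$. The equation $ve=0$ in $\Lambda^{q-1}B\otimes C$ says that the contraction of $e$ with $\gamma\circ v\in B^*$ vanishes for every $\gamma\in C^*$. As this holds for all $v$, we get $e\in\Lambda^q(M_0^V)$. Finally $M_0^V=H^0(E)$ by Lemma 2.1, and $e\neq 0$. Hence $h^0(E)\geq q$. ∎

*Proof of Theorem 1.4(1).* Suppose that $E$ is not stable. Then it has a saturated subsheaf $F$ of rank $0<q<r$ with $c_1(F)\ge0$. The subsheaf $(E/F)^\vee\subset E^\vee$ has rank $r-q$ and the same first Chern class. One of $q$ and $r-q$ is at most $N/2$. Theorem 4.2, applied to $E$ or to $E^\vee$, contradicts the hypothesis on sections. ∎

*Proof of Theorem 1.1.* Corollary 3.3(1) applies to both $E$ and $E^\vee$. So the hypotheses of Theorem 1.4(1) hold. ∎

## 5. Tannakian arguments

### 5.1. The group $H_E$

Let $E=\mathcal E(M)$ be a stable instanton bundle. Tensor products of polystable vector bundles are polystable [HL, Theorem 3.2.11]. A nonzero morphism between stable vector bundles of degree zero is an isomorphism. It follows that $\langle E\rangle$ is a semisimple tannakian category, whose simple objects are stable bundles.

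Fix $v\ne0$ and use the fibre at $[v]$ as fibre functor. The Tannaka group $H_E$ is a reductive subgroup of $SL(E_v)$ that acts irreducibly. A nontrivial finite quotient of $H_E$ would define a nontrivial connected étale cover of $\mathbb P^N$. Thus $H_E$ is connected, and hence semisimple.

The category generated by several stable instantons is defined in the same way. Its group is connected for the same reason.

### 5.2. The semisimple quotient

Let $\mathcal T_M^+$ be the category of direct summands of sums of tensor words in $M$ and $M^*$. All its objects are pure, so they have nonnegative superdimension. Let $\mathcal N$ be the ideal of negligible morphisms. It consists of those $f$ with $\operatorname{str}(gf)=0$ for every morphism $g$ in the opposite direction.

**Proposition 5.1.** *The functor $\mathcal E$ induces a tensor equivalence*
$$\mathcal T_M^+/\mathcal N\ \cong\ \langle E\rangle\ \cong\ \mathrm{Rep}(H_E),$$
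*under which $DS_v$ becomes the forgetful functor.*

*Proof.* The functor $\mathcal E$ is full by Corollary 2.2. It is essentially surjective, since idempotents lift along surjections of finite dimensional algebras. It preserves traces, and $\mathrm{Rep}(H_E)$ has no nonzero negligible morphisms. So the morphisms that it kills are exactly those in $\mathcal N$. ∎

By Corollary 2.2, passing to this quotient does not change the morphisms between objects whose amplitudes have sum at most $N$. This allows us to lift the adjoint representation together with its bracket.

## 6. The superalgebra of a simple factor

In this section $N\ge7$, the instanton bundle $E=\mathcal E(M)$ is stable, and $\mathfrak h$ is a simple ideal of $\mathrm{Lie}(H_E)$.

We use the following theorem of Kac [K, §§2.3–2.4]. A finite dimensional complex Lie superalgebra with nondegenerate Killing form is a direct sum of simple ideals, and all its derivations are inner. Each simple ideal with nonzero odd part is isomorphic to $\mathfrak{sl}(a|b)$ with $a\ne b$, to an algebra $\mathfrak{osp}(a|2b)$, to $F(4)$, or to $G(3)$.

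### 6.1. Construction

**Proposition 6.1.** *There is a simple graded Lie subsuperalgebra $\mathfrak g=\bigoplus_{i=-2}^2\mathfrak g_i$ of $\mathfrak{gl}(M)$ with the following properties.*

1. *It is a direct summand of the module $M\otimes M^*$, and $DS_v(\mathfrak g)=\mathfrak h$.*
2. *Its Killing form is nondegenerate.*
3. *Its grading is given by $\operatorname{ad}\eta$ for some $\eta\in\mathfrak g_0$.*
4. *Each $w\in V$ acts on it as $\operatorname{ad}x_w$. The map $w\mapsto x_w$ embeds $V$ in $\mathfrak g_1$, and $[x_w,x_{w'}]=0$.*

*Proof.* The subspace $\mathfrak h\subset\operatorname{End}(E_v)$ is an irreducible representation of $H_E$. It corresponds to a stable direct summand $\mathfrak a$ of $E\otimes E^\vee$. This summand is closed under the commutator and has nondegenerate Killing form, since both assertions can be checked on one fibre.

The module $M\otimes M^*$ has amplitude at most 2. By Corollary 2.2 the projector onto $\mathfrak a$ lifts to a unique idempotent. Let $\mathfrak g$ be its image. The superbracket induces a morphism
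$$\mathfrak g\otimes\mathfrak g\longrightarrow(M\otimes M^*)/\mathfrak g$$
which $\mathcal E$ sends to zero. The amplitudes are at most 4 and 2, so this morphism is zero. Hence $\mathfrak g$ is a subalgebra, and (1) holds.

The Killing form is built from the bracket, the symmetry and the duality morphisms. It therefore defines a morphism $\mathfrak g\to\mathfrak g^*$ which $\mathcal E$ sends to the Killing form of $\mathfrak a$. By Corollary 2.2 it is invertible. This proves (2).

The grading operator and the elements of $V$ are derivations of $\mathfrak g$. They are inner by Kac's theorem, which gives $\eta$ and the $x_w$. Since the centre of $\mathfrak g$ is zero, $x_w$ is linear in $w$ and $[x_w,x_{w'}]=0$.

The simple ideals of $\mathfrak g$ are stable under inner derivations, so they are direct summands of the module $\mathfrak g$. But $\operatorname{End}(\mathfrak g)=\operatorname{End}(\mathfrak a)=\mathbb C$, where $\operatorname{End}$ denotes endomorphisms of modules and of bundles respectively. Thus $\mathfrak g$ is simple.

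Finally, suppose $x_w=0$ for some $w\neq0$. Then $\mathfrak g=DS_w(\mathfrak g)$ is concentrated in degree zero. So $\mathfrak a$ is a trivial bundle of rank at least 3, contrary to its stability. ∎

### 6.2. The exceptional superalgebras

**Lemma 6.2.** *The superalgebra $\mathfrak g$ is neither $F(4)$ nor $G(3)$.*

*Proof.* In both cases the odd part has dimension at most 16 and is irreducible under the even part. Here the odd part is $\mathfrak g_{-1}\oplus\mathfrak g_1$, and the two summands are dual under the Killing form. As $\dim V\geq8$, this forces $\mathfrak g_1=\{x_w:w\in V\}$.

Purity gives $\mathfrak g_2=[x_v,\mathfrak g_1]=0$, and then $\mathfrak g_{-2}=0$ by duality. The even part is therefore $\mathfrak g_0$. It preserves $\mathfrak g_1$, which is a contradiction. ∎

### 6.3. The standard representation

*Proof of Theorem 1.4(2).* By Proposition 6.1 and Lemma 6.2, we have $\mathfrak g=\mathfrak{sl}(W)$ with $\operatorname{sdim}W\ne0$, or $\mathfrak g=\mathfrak{osp}(W)$. We make $W$ into a module to which Lemma 3.1 applies.

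The irreducible representation $W$ is generated by any homogeneous eigenvector of $\eta$. So $\eta$ is diagonalizable on $W$ and its eigenvalues differ by integers. Moreover, two eigenvectors have the same parity exactly when their eigenvalues differ by an even integer.

After shifting the eigenvalues, and changing the parity if necessary, we obtain a $\mathbb Z$-grading on $W$ compatible with its parity. The operators $x_w$ make it a module.

*The case $\mathfrak g=\mathfrak{sl}(W)$.* Here $W\otimes W^*=\mathfrak g\oplus\mathbb C$ is pure. Hence, for each $w\ne0$, the space $DS_w(W)$ is concentrated in one degree. The dimension of each graded piece is upper semicontinuous in $w$, so this degree is constant. After a further shift, $W$ is pure. Since $\mathfrak g$ has amplitude at most 2, any two degrees of $W$ differ by at most 2.

*The case $\mathfrak g=\mathfrak{osp}(W)$.* The invariant form pairs the eigenspaces of $\eta$ for $\lambda$ and $-\lambda$, and these have the same parity. So all eigenvalues are integers, and we use them as the grading without any shift. As a module, $\mathfrak g$ is then $\Lambda^2W$ or $\mathrm{Sym}^2W$.

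For every $w\neq 0$, the corresponding square of $DS_w(W)$ lies in degree zero and has dimension $\dim\mathfrak h\geq3$. We claim that $DS_w(W)$ lies in degree zero. If its dimension is at least 3, the degrees of any two distinct vectors of a homogeneous basis have sum zero, so all degrees vanish. If its dimension is 2, the squares of both basis vectors must be nonzero, with the same conclusion. Thus $W$ is pure.

Let $\ell$ be the top degree of $W$, and suppose $\ell\geq1$. Purity gives $W_\ell=vW_{\ell-1}$, so $W_{\ell-1}\neq0$. Then $\mathfrak g$ contains $W_\ell\otimes W_{\ell-1}$, and therefore $2\ell-1\le2$. As $W$ is selfdual, its degrees lie in $\{-1,0,1\}$.

In both cases $W\ne W_0$, because $x_v\neq0$. Lemma 3.1 gives
$$m:=\dim DS_v(W)\ge N-1.$$
Since $DS_v$ is a symmetric tensor functor, $\mathfrak h=DS_v(\mathfrak g)$ is the special linear, orthogonal or symplectic Lie algebra of $DS_v(W)$. ∎

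## 7. Proof of the structure theorems

Let $E$ be a mathematical instanton on $\mathbb P^{2n+1}$. It is stable by Theorem 1.1, so $H_E$ is a connected irreducible subgroup of $SL_{2n}$. By Corollary 3.3(2), it is not contained in an orthogonal group.

For Theorem 1.2 it suffices to show that $H_E$ is $SL_{2n}$ or $Sp_{2n}$. The two groups are then distinguished by the selfduality of $E$ when $n\ge 2$, and they coincide when $n=1$.

### 7.1. The cases $n=1,2$

For $n=1$ the only possibility is $SL_2$.

The connected irreducible subgroups of $SL_4$ are $SL_4$, $Sp_4$, $SO_4$, and $SL_2$ acting by the third symmetric power. The group $SO_4$ has already been excluded.

In the last case, $E$ would be the third symmetric power of a rank two bundle with trivial determinant. Its Chern roots would have the form $\pm x,\pm3x$, so $100c_4=9c_2^2$. But $c_2=kh^2$ and $c_4=\frac12k(k+1)h^4$. The resulting equation $50k(k+1)=9k^2$ has no positive solution.

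### 7.2. The case $n\ge3$

Let $\mathfrak h$ be a simple ideal of $\mathrm{Lie}(H_E)$. The representation $E_v$ is an external tensor product of nontrivial irreducible representations of the simple ideals. Let $R$ be the factor belonging to $\mathfrak h$. Then $\dim R$ divides $2n$.

By Theorem 1.4(2), $\mathfrak h$ is $\mathfrak{sl}_m$, $\mathfrak{so}_m$ or $\mathfrak{sp}_m$ with $m\ge2n\ge6$. In this range, the only nontrivial irreducible representations of dimension less than $m$ are the two four dimensional representations of $\mathfrak{so}_6$. They cannot occur, since $m=6$ forces $2n=6$.

Consequently $\dim R=m=2n$ and $\mathrm{Lie}(H_E)=\mathfrak h$. Up to an automorphism of $\mathfrak h$, the representation $R$ is the standard one. The orthogonal case is excluded, so $H_E$ is $SL_{2n}$ or $Sp_{2n}$. This proves Theorem 1.2. ∎

### 7.3. The product theorem

Let $H$ be the Tannaka group of the category generated by $E_1,\dots,E_s$. It is a connected subgroup of $\prod_iH_{E_i}$ and surjects onto every factor. The Lie algebras of the factors are simple.

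Suppose that $H$ is a proper subgroup. By Goursat's lemma there are $i\ne j$ such that the image of $\mathrm{Lie}(H)$ in
$$\mathrm{Lie}(H_{E_i})\oplus\mathrm{Lie}(H_{E_j})$$
is the graph of an isomorphism. The two groups are then of the same type. Every automorphism of $\mathfrak{sl}_{2n}$ or $\mathfrak{sp}_{2n}$ carries the standard representation to itself or to its dual.

Since $H$ is connected, its representations on the fibres of $E_i$ and $E_j$ are isomorphic or dual. Hence $E_i\cong E_j$ or $E_i\cong E_j^\vee$, contrary to the hypothesis. This proves Theorem 1.3. ∎
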